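\documentclass[12pt,a4paper]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{iconjecture}{Conjecture}
\newtheorem{itheorem}[iconjecture]{Theorem}
\newtheorem{icorollary}[iconjecture]{Corollary}
\theoremstyle{definition}
\newtheorem{iremark}[iconjecture]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{pkt}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\sA}{\mathcal A}
\newcommand{\sM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
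\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Families of cyclic covers with infinitely many\\ complex multiplication fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}\addcontentsline{toc}{chapter}{Introduction}

We determine all families of cyclic covers of $\bP^1$ that have infinitely many fibers with complex multiplication ($CM$). A curve has $CM$ if its Jacobian is of $CM$ type, and fibers are counted up to isomorphism.

A \emph{datum} $(m;d_1,\dots,d_N)$ consists of $N\geq4$ nonzero elements of $G=\Z/(m)$ that generate $G$ and have sum zero. It defines the family of smooth projective curves
$$y^m=(x-x_1)^{d_1}\cdots(x-x_N)^{d_N}$$
with varying branch points $x_k$. We identify data that differ by a permutation and by multiplication with a unit of $\Z/(m)$. An exponent in a datum indicates a repeated entry. These families have been studied in connection with the following conjecture of R.~Coleman \cite{Co}.

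\begin{iconjecture}
For each $g\geq4$ only finitely many complex curves of genus $g$ have $CM$.
\end{iconjecture}

\begin{iremark}
Cyclic covers gave counterexamples for $g=4,6$ in the work of J.~de Jong and R.~Noot \cite{dJN} and of E.~Viehweg and K.~Zuo \cite{VZ}. J.~C.~Rohde \cite{Ro} proved that exactly 19 families have a pure $(1,n)$-$VHS$, a condition which forces the $CM$ fibers to be dense. He thereby obtained counterexamples for $g=5,7$. B.~Moonen \cite{Mo1} showed that these 19 families and the family of all genus 2 curves are the only ones that fill out a Shimura subvariety of $\sA_g$. By the Andr\'e--Oort conjecture for $\sA_g$, proved by J.~Tsimerman \cite{Ts}, these are the only families with Zariski dense $CM$ fibers.

A family with $N\geq5$ may still have infinitely many $CM$ fibers on a proper subvariety of its base. For $g\geq8$ this has been excluded for hyperelliptic curves by X.~Lu, K.~Zuo and B.~Moonen \cite{LZ,Mo2}, and for the curves $y^m=f(x)$ with separable $f$ by K.~Chen, X.~Lu and K.~Zuo \cite{CLZ}. A recent preprint of J.~Chen \cite{Ch} proves Coleman's conjecture for $g\geq1000$.
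\end{iremark}

We settle the question for every degree, every choice of branch indices and every genus.

\begin{itheorem}\label{main}
Exactly 29 families of cyclic covers of $\bP^1$ have infinitely many $CM$ fibers. They are the 20 families of Rohde and Moonen, recalled in \ref{moonen}, and the following nine.
\begin{center}
\begin{tabular}{|c|l|}\hline
genus & data\\ \hline\hline
$3$ & $(2;1^8)$\\ \hline
$4$ & $(2;1^{10})$, \ $(4;1,3,2^4)$\\ \hline
$5$ & $(2;1^{12})$, \ $(4;1,1,2^5)$, \ $(4;1^4,2,2)$, \ $(6;2,4,3^4)$\\ \hline
$7$ & $(6;1,1,2,2,3,3)$, \ $(6;2^3,3^4)$\\ \hline
\end{tabular}
\end{center}
\end{itheorem}

The nine families contain known Shimura subvarieties. The content of the theorem is that no further family contains one of positive dimension. Since each genus has only finitely many data, we obtain:

\begin{icorollary}
Let $g\geq2$. The number of cyclic covers of $\bP^1$ of genus $g$ with $CM$ is finite if and only if $g\geq8$. The number of hyperelliptic curves of genus $g$ with $CM$ is finite if and only if $g\geq6$.
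\end{icorollary}

We do not prove Coleman's conjecture for arbitrary curves of genus $g\geq8$. Our arguments use the cyclic group throughout.

Chapter 1 reduces the problem to Shimura curves, by the method of \cite{CLZ}, and shows that for $N\geq5$ the family of covers exists over an \'etale cover of the Shimura curve. In Chapter 2 we bound the flat part of each eigenspace. The wedge product of flat forms on the quotient surface is used there as in \cite{LZ,CLZ}. In Chapter 3 we find a numerical condition on colliding branch points and list its solutions. Chapter 4 bounds the part of the Hodge bundle that is not flat. The rank bound in Theorem \ref{rank}(1) and the rank one property in Lemma \ref{node} are due to J.~Chen \cite[Theorem 4.1 and Lemma 3.1]{Ch}. Since we need a variant, we include proofs, which rest on the same two cohomology classes as his. Chapter 5 contains the classification. For $N=4$ we rely on Moonen's theorem.

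\chapter{Shimura curves in families of cyclic covers}

In this chapter we fix the notation and construct the family that is studied in the rest of the paper.

\section{The eigenspace decomposition}

\begin{pkt}\label{basic}
We identify a branch point with its number $k$. Its \emph{index} is $d_k$, and its \emph{order} is the order of $d_k$ in $G$. Let $t$ be the number of points of order 2, and let $T$ be the set of all other points. The genus is given by
$$2g-2=-2m+\sum_k\bigl(m-\gcd(m,d_k)\bigr).$$
For $m>2$ one has $|T|\geq2$. If $|T|=2$, the curves are hyperelliptic, since the quotient by the involution of $G$ is a cyclic cover with two branch points.

For $0\neq j\in\Z/(m)$ let $\mu_k(j)$ be the fractional part of $jd_k/m$, and put
$$S_j=\{k:\mu_k(j)\neq0\},\qquad p_j=\sum_k\mu_k(j)-1,\qquad w_j=\prod_k(x-x_k)^{-\mu_k(j)}dx .$$
The space $E$ of holomorphic 1-forms is the sum of the eigenspaces
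$$E_j=\{Pw_j: P\in\C[x],\ \deg P<p_j\},$$
and the eigenspaces of the first cohomology are $H_j=E_j\oplus\overline{E_{-j}}$ (see \cite[Chapter 2]{Ro} or \cite[Section 2]{Mo1}). We call $j$ \emph{definite} if $p_jp_{-j}=0$, and \emph{indefinite} otherwise.
\end{pkt}

The next lemma is a classical fact about Lauricella functions with finite monodromy.

\begin{lemma}\label{definite}
If $N\geq5$ and all units $j$ are definite, the datum is $(6;1^4,2)$ or $(6;1^6)$.
\end{lemma}
\begin{proof}
Write $\mu_k=\mu_k(1)$. We may assume $\sum\mu_k=1$. On the sum of the $H_j$ with $j$ a unit, the pure braid group preserves a lattice and a definite Hermitian form. Hence it acts on $H_1$ through a finite group. The Dehn twist $T_{kl}$ acts as a reflection with eigenvalue $\exp(\pm2\pi i(\mu_k+\mu_l))$. The roots of these reflections span $H_1$, and $T_{kl}$ does not commute with $T_{kl'}$ for $l\neq l'$ (see the matrices in \cite[Section 3.3]{Ro}). Thus we have an irreducible finite reflection group of rank $N-2\geq3$.

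By the classification \cite{ST}, a reflection of order $\geq4$ in such a group is a diagonal element of a monomial group, and every reflection that does not commute with it has order 2. If $T_{12}$ had order $\geq4$, then $\mu_1+\mu_l=\mu_2+\mu_l=\frac12$ for all $l\geq3$. This gives $\mu_1+\dots+\mu_4=1$, which is impossible. Hence all sums $\mu_k+\mu_l$ lie in $\{\frac13,\frac12,\frac23\}$. So either all $\mu_k$ are multiples of $\frac16$, or all are odd multiples of $\frac1{12}$. In the second case at most one of them is less than $\frac14$, and their sum exceeds 1. The first case gives the two data.
\end{proof}

\section{The reduction to Shimura curves}

A node of a stable $N$-pointed rational curve divides the branch points into two \emph{sides} $I$ and $J$. Put $d_I=\sum_{k\in I}d_k$, let $n$ be the order of $d_I$, and let $G_I$ be the subgroup generated by the indices in $I$. The admissible $G$-cover has $m/n$ nodes above the given node.

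\begin{lemma}\label{tree}
Assume that the admissible cover is of compact type. Then for each node, after exchanging the sides if necessary, $G_I=\langle d_I\rangle$ and $G_J=G$. In particular $n\geq2$, and all components of the cover have positive genus.
\end{lemma}
\begin{proof}
Contracting the other edges of the dual graph gives a tree with $m/n$ edges and $m/|G_I|+m/|G_J|$ vertices. Since both groups contain $d_I$, the first statement follows. Each component is therefore a cyclic cover of $\bP^1$ with at least three branch points, and such a cover is not rational.
\end{proof}

Let $Y\subset\sA_g$ be the set of Jacobians of the family.

\begin{proposition}\label{reduction}
If $Y$ contains infinitely many $CM$ points, then its closure contains a Shimura curve that meets $Y$.
\end{proposition}
\begin{proof}
By \cite{Ts}, the components of the Zariski closure of a set of $CM$ points are Shimura subvarieties. So we can choose a Shimura subvariety $Z\subset\overline Y$ of minimal positive dimension among those that meet $Y$. It contains no proper Shimura subvariety of positive dimension, since the Hecke translates of such a subvariety in $Z$ are dense and one of them would meet $Y$. In particular the adjoint group of $Z$ is $\Q$-simple.

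Assume $\dim Z\geq2$. Then the Baily--Borel boundary of $Z$ has codimension at least 2. The locus $\sA_g^{\rm dec}$ of products of principally polarized Abelian varieties is a finite union of Shimura subvarieties, so it meets $Z$ in a finite set. Hence $Z\setminus\sA_g^{\rm dec}$ contains a complete curve. By Lemma \ref{tree} the quasi-finite map $\sM_{0,N}\to\sA_g\setminus\sA_g^{\rm dec}$ is proper. Thus the affine variety $\sM_{0,N}$ contains a complete curve, which is absurd.
\end{proof}

\section{The family over a Shimura curve}

From here to the end of Section \ref{six} we assume that $N\geq5$ and that $Z\subset\overline Y$ is a Shimura curve meeting $Y$.

\begin{construction}
Choose a finite cover $\Gamma\backslash\bH$ of $Z$, with $\Gamma\subset\SL_2(\R)$ a neat arithmetic group, over which the Abelian scheme exists and has a level 3 structure. By Torelli's theorem in its precise form \cite{Se}, the generic fiber becomes a Jacobian over a smooth cover $B\to\Gamma\backslash\bH$ of degree at most 2, and of degree 1 if the generic curve is hyperelliptic. We take the degree minimal. Because of the level structure the action of $G$ is defined over $\C(B)$. The curve extends to a family $S\to B$ of stable curves of compact type. By Lemma \ref{tree} its fibers are the admissible covers.
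\end{construction}

\begin{lemma}\label{etale}
The map $B\to\Gamma\backslash\bH$ is \'etale.
\end{lemma}
\begin{proof}
Suppose that it ramifies at $b$. The deck involution lifts to $S$ and induces $-1$ on the Abelian scheme. So the fiber $C_b$ has an automorphism $\sigma$ that acts as $-1$ on $H^1$. It preserves each component and fixes each node. It is an involution commuting with $G$, since automorphisms of $C_b$ act faithfully on $H^1$.

Let $C$ be a component with stabilizer $G_C$, and suppose that $\sigma|_C\notin G_C$. Then $G_C$ acts faithfully on $C/\sigma\cong\bP^1$. All points of $C$ with nontrivial stabilizer in $G_C$ lie over the two fixed points of this action. Hence $C\to C/G_C$ has at most four branch points, and $C\neq C_b$ because $N\geq5$. A node on $C$ has nontrivial stabilizer and is fixed by $\sigma$, so it is the only point over one of the two fixed points. Its stabilizer $G_C\times\langle\sigma\rangle$ is cyclic, and therefore $|G_C|$ is odd. Since $C\to C/G_C$ has at least three branch points, it has exactly three, and only one of them is a node. This node has a stabilizer of odd order in $G$. Thus the adjacent component $C'$ also satisfies $\sigma|_{C'}\notin G_{C'}$. It follows that $C_b=C\cup C'$ and $N=4$, a contradiction.

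Hence $\sigma$ is the involution of $G$. This involution then acts as $-1$ on the cohomology of every fiber. So the generic curve is hyperelliptic and the map has degree 1.
\end{proof}

After a further finite \'etale cover the branch points are sections. Let $\bar B$ be the smooth compactification of $B$. The points of $\bar B\setminus B$ are the \emph{cusps}. We obtain a nonconstant map $\bar B\to\overline{\sM}_{0,N}$, and we write $B^0$ for the preimage of $\sM_{0,N}$.

\begin{definition}
An \emph{edge} $I|J$ is a node of the stable rational curve over a point $b\in\bar B\setminus B^0$. It is \emph{interior} if $b\in B$, and \emph{cuspidal} otherwise. A set of branch points is \emph{rigid} if all its cross ratios are constant on $B$.
\end{definition}

\begin{pkt}\label{cross}
The points of a rigid set are constant in a suitable coordinate $x$. A nonconstant cross ratio takes the values $0$, $1$ and $\infty$ on $\bar B$. Hence, if four points are not rigid, each of their three divisions into two pairs is induced by an edge. If they are rigid, none is. In particular there is at least one edge.
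\end{pkt}

\begin{pkt}\label{satake}
Let $H$ be the real variation of Hodge structures of $S\to B$, with intersection form $\langle\cdot,\cdot\rangle$. By Satake's classification \cite{Sa} there is an orthogonal decomposition
$$H=(V\otimes U)\oplus W .$$
Here $V$ is the standard variation of rank 2 on $\bH$, the local system $U$ is orthogonal of type $(0,0)$, and the Hodge decomposition of $W$ is flat. Accordingly $E=A\oplus F$, where $A=V^{1,0}\otimes U$ and $F=W^{1,0}$ is flat. The group $G$ respects these decompositions and commutes with $\SL_2(\R)$. We put
$$r={\rm rank}\,U,\qquad r_j={\rm rank}\,U_j={\rm rank}\,A_j,\qquad\mbox{so that}\quad r_j=r_{-j},\quad r=\sum_j r_j.$$
For a local coordinate $\tau$ let $\theta(\eta,\eta')=\langle\nabla_{\partial/\partial\tau}\eta,\eta'\rangle$. This symmetric form on $E$ has kernel $F$, and on $A$ it is a nonzero multiple of the scalar product of $U$.

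The period map is linear in suitable coordinates. At $b\in B$ there are a coordinate $\tau$ centered at $b$ and a linear map $L:E_b\to\overline{E_b}$ with
\begin{equation}\label{linear}
E_\tau=\{\eta+\tau L\eta:\eta\in E_b\}.
\end{equation}
Near a cusp, $E$ is spanned by $F$ and the vectors $(e_1+\tau e_2)\otimes u$, where $e_1,e_2$ is a flat basis of $V$, $u$ is a flat section of $U$, and $\im\tau\to\infty$. The monodromy of $U$ and $W$ around a cusp is unipotent and hence trivial.
\end{pkt}

\chapter{The flat part of an eigenspace}

In this chapter we show that $F_j$ cannot be much larger than the type of $H_j$ forces it to be. We work near a general point of $B^0$, and a dot denotes the derivative with respect to $\tau$.

\section{Rigid sets of branch points}

The form $\theta$ is the pairing of the Kodaira--Spencer class with the product of two 1-forms. Up to a nonzero constant this gives
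\begin{equation}\label{hankel}
\theta(Pw_j,Qw_{-j})=\sum_{k\in S_j}\frac{\dot x_k\,P(x_k)Q(x_k)}{\prod_{l\in S_j\setminus\{k\}}(x_k-x_l)} .
\end{equation}
If $j$ is indefinite, the products $Pw_j\cdot Qw_{-j}$ span the cotangent space of the moduli space of the points in $S_j$. Hence
\begin{equation}\label{rj}
r_j=0\quad\Longleftrightarrow\quad j\mbox{ is definite or }S_j\mbox{ is rigid.}
\end{equation}
In particular $r_j\geq1$ for every indefinite unit $j$.

\begin{lemma}\label{fixed}
Assume that some indefinite $j$ has $|S_j|=N$. If a rigid set has a complement of $s$ points, then it has at most $s+2$ elements.
\end{lemma}
\begin{proof}
Choose the coordinate so that only $x_1,\dots,x_s$ move, and put $f=\prod_{k\leq s}(x-x_k)$. Suppose that $N\geq2s+3$. Since $p_j+p_{-j}=N-2$, we may assume $p_j>s$. For a polynomial $P$ of degree less than $p_j-s$ with constant coefficients, $\eta=Pfw_j$ is a section of $F$ by \eqref{hankel}. As $F$ is flat,
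$$\nabla_{\partial/\partial\tau}\eta=-\sum_{k\leq s}(1-\mu_k(j))\,\dot x_k\,\frac{Pf}{x-x_k}\,w_j$$
is again a section of $F$. By \eqref{hankel} we get $\sum_{k\leq s}c_k\dot x_k^2P(x_k)Q(x_k)=0$ for all $Q$ of degree less than $p_{-j}$, with nonzero $c_k$ independent of $P$ and $Q$. The products $PQ$ span the polynomials of degree at most $N-4-s$, and $N-4-s\geq s-1$. Hence all $\dot x_k$ vanish, a contradiction.
\end{proof}

\section{The rank of the Higgs field}

\begin{pkt}\label{integral}
A flat section $\eta$ of $F_j$ over a disc has constant periods. Differentiating its Abelian integral and projecting to the eigenspace, we extend it to a closed holomorphic 1-form $\tilde\eta$ on the part of $S$ over the disc, with the same character. Assume that $F_j$ and $F_{-j}$ are both nonzero. For flat $\eta\in F_j$ and $\eta'\in F_{-j}$ the holomorphic 2-form $\tilde\eta\wedge\tilde\eta'$ is $G$-invariant. It vanishes, because $E$ has no invariants. Thus all these forms define the same foliation. Since they are closed, their ratios are \emph{first integrals}, that is, constant along the leaves. Likewise $\tilde\eta/dX$ is a first integral if $X$ is a nonconstant one.
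\end{pkt}

\begin{proposition}\label{maxrank}
Let $j$ be a unit. Then either $r_j=\min(p_j,p_{-j})$ or $p_j=p_{-j}=r_j+1$. In the second case $F_j$ and $F_{-j}$ are spanned by $fw_j$ and $fw_{-j}$ with the same polynomial $f$.
\end{proposition}
\begin{proof}
Assume $r_j<\min(p_j,p_{-j})$. By \eqref{hankel}, $\theta(Pw_j,Qw_{-j})=\xi(PQ)$ for a nonzero linear form $\xi$ on the binary forms of degree $N-4$. By Sylvester's theorem \cite[Theorem 1.44]{IK}, the ideal apolar to $\xi$ is generated by two forms of degrees $s\leq s'$ with $s+s'=N-2$, and the pairing has rank $\min(p_j,p_{-j},s)$. Hence $s=r_j$ and $s'>\max(p_j,p_{-j})$. If $f$ is the generator of degree $s$, then $F_{\pm j}$ consists of all forms $Pfw_{\pm j}$ in $E_{\pm j}$.

Suppose that $\dim F_j\geq2$. The ratios of a flat basis of $F_j$ embed the $x$-line as a rational normal curve. They are first integrals, so this curve does not depend on $\tau$. Thus some coordinate $X$ on the $x$-line is a first integral. For a nonzero flat $\eta\in F_j$ the rational function $(\tilde\eta/dX)^m$ of $X$ is then independent of $\tau$. The branch points are the points where its order is not divisible by $m$. So they are constant, a contradiction. The same argument applies to $F_{-j}$.
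\end{proof}

\chapter{The collision of branch points}

Here we compare the linearity of the period map with the explicit 1-forms near an edge. This leaves very few ways in which branch points can collide.

\section{A necessary condition}

Let $\gamma$ be a union of disjoint circles that bounds a part of a smooth fiber. For holomorphic forms whose periods on these circles vanish, put
$$R(\eta,\eta')=\int_\gamma\Bigl(\int\eta\Bigr)\eta' .$$
By Stokes' theorem, and with a suitable orientation, this is the intersection number of the classes of $\eta$ and $\eta'$ on the bounded part. So $R$ is the restriction of a flat bilinear form.

\begin{lemma}\label{node}
Consider a node of a fiber $C_b$ with $b\in B$. Let $\pi$ be the projection of $H_b$ onto the cohomology of one side of the node, and let $\alpha,\beta\in E_b^\vee$ be the evaluations at the two branches. Then
\begin{equation}\label{R0}
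R_0(\eta,\eta'):=\theta(\eta,\pi\eta')-\theta(\pi\eta,\eta')
\end{equation}
is a nonzero multiple of $\alpha\wedge\beta$, and $S$ is smooth at the node. A form that is supported on one side and does not vanish at the node does not lie in $F$.
\end{lemma}
\begin{proof}
For the vanishing cycle one has $R(\eta,\eta')=\langle\pi\eta,\eta'\rangle$. Since $\pi$ preserves the isotropic spaces $E_b$ and $\overline{E_b}$, we get $R=\tau R_0$ in the frame \eqref{linear}. On the other hand, let $zw=q(\tau)$ be a local equation of $S$, and expand
$$\eta+\tau L\eta=\sum_{k\geq1}\bigl(\alpha_k(\eta)z^{k-1}dz+\beta_k(\eta)w^{k-1}dw\bigr)$$
with coefficients holomorphic in $\tau$. Then
$$R=\pm2\pi i\sum_{k\geq1}\frac{q^k}{k}\,\alpha_k\wedge\beta_k=\pm2\pi i\,q\,\bigl(\alpha\wedge\beta+O(\tau)\bigr).$$
Both adjacent components have positive genus, so $\alpha\wedge\beta\neq0$. Comparing the two expressions proves the first statements. A form $\eta$ as in the last statement has $R_0(\eta,\cdot)\neq0$, while $\eta\in F$ and $\pi\eta\in\{0,\eta\}$ would give $R_0(\eta,\cdot)=0$.
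\end{proof}

For an edge $I|J$ and $jd_I\neq0$ we write
$$\mu_I(j):=\sum_{k\in I}\mu_k(j)=p^I_j+\varepsilon_j\qquad\mbox{with }p^I_j\in\Z\mbox{ and }0<\varepsilon_j<1,$$
and we define $p^J_j$ in the same way. Then $p_j=p_j^I+p_j^J$ and $p^I_j+p^I_{-j}=|I\cap S_j|-1$. For an interior edge, $p^I_j$ is the dimension of the part of $E_j$ supported over the side $I$ of the singular fiber.

\begin{proposition}\label{condition}
Let $jd_I\neq0$ and $\kappa_j=\min(p^I_j,p^J_{-j})$. Then $\kappa_j\leq1$ if the edge is interior and $\varepsilon_j=1/n$. In all other cases $\kappa_j=0$.
\end{proposition}
\begin{proof}
Choose the coordinate on the nearby fibers so that the points of $I$ tend to $0$ and those of $J$ tend to $\infty$. Let $\gamma$ be the preimage of the unit circle, and consider $R$ on $E_j\times E_{-j}$. After scaling, the basis $x^lw_j$ of $E_j$ converges on the unit circle to $x^{l-\mu_I(j)}dx$, where $0\leq l<p_j$. Two such limit forms, for $j$ and $-j$, have nonzero pairing exactly if $l+l'=p^I_j+p^I_{-j}-1$. Put $l=p^I_j-1-k$ and $l'=p^I_{-j}+k$. The admissible values are $-\kappa_{-j}\leq k<\kappa_j$. By semicontinuity, on the nearby fibers
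\begin{equation}\label{lower}
{\rm rank}\,R|_{E_j\times E_{-j}}\geq\kappa_j+\kappa_{-j}.
\end{equation}

At a cusp, $R$ is a polynomial in $\tau$ in the frame of \ref{satake}. The forms of this frame have $L^2$-norm $O(\sqrt{\im\tau})$. They have no periods on $\gamma$, and $\gamma$ is homotopic to the middle circles of annuli whose moduli grow linearly in $\im\tau$. By the Laurent expansion they are exponentially small on these circles. Hence $R=0$, and $\kappa_j=0$.

For an interior edge, $R$ is the sum of the forms $\tau R_0$ of the $m/n$ nodes. These nodes are permuted by $G$, so their forms agree on $E_j\times E_{-j}$. Let $\alpha$ belong to the branch over $I$. On this branch a form of $E_j$ vanishes to an order congruent to $n\varepsilon_j-1$ modulo $n$, and so does a form of $E_{-j}$ on the other branch. Thus $\alpha\otimes\beta$ vanishes on $E_j\times E_{-j}$ unless $\varepsilon_j=1/n$ and $\kappa_j>0$. In the same way $\beta\otimes\alpha$ vanishes there unless $\varepsilon_{-j}=1/n$ and $\kappa_{-j}>0$. Each of the two has rank at most one, so \eqref{lower} gives the statement.
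\end{proof}

\begin{corollary}\label{cusp}
If some unit is indefinite, every cuspidal edge has $d_I=0$. If in addition there is a cusp, all units are indefinite.
\end{corollary}
\begin{proof}
Let $j$ be a unit and $d_I\neq0$. Then $p^I_j+p^I_{-j}$ and $p^J_j+p^J_{-j}$ are positive, and $\kappa_j=\kappa_{-j}=0$ forces $p_jp_{-j}=0$. If $d_I=0$, then $\mu_I(j)$ and $\mu_J(j)$ are positive integers for every unit $j$, so $p_j\geq1$.
\end{proof}

\section{The list of interior edges}

\begin{pkt}\label{gaps}
Let $I$ be a side of an interior edge with $G_I=\langle d_I\rangle$. Let $C_I$ be a connected $G_I$-cover of $\bP^1$ whose indices are those of $I$ together with $-d_I$. It is totally ramified over the last point. By \ref{basic}, the Weierstrass gaps there are the numbers $n\varepsilon_j+ln$ with $0\leq l<p_j^I$. We call them the gaps of $I$. The non-gaps form a semigroup containing $n$.

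The curve $C_I$ has genus 1 exactly if $I$ consists of three points of order 2, or of two points of order 3 with the same index, or of one point of order 2 and one of order 3 or 4. An interior edge that has such a side is called \emph{elliptic}.
\end{pkt}

\begin{proposition}\label{list}
An interior edge that is not elliptic satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $n=2<m$, and one side consists of at least five points of order 2.
\item[(b)] The datum is $(4;1^4,2,2)$ and one side has the indices $1,2,2$, or the datum is $(5;1^5)$, $(8;1^4,4)$ or $(10;1^3,2,5)$.
\item[(c)] The datum is $(6;1,1,4,3^t)$ or $(6;1,4,4,3^t)$ with $t\geq2$, or $(6;1,1,2,2,3,3)$. One side consists of all points of order 2 and one further point.
\item[(d)] $m=6$, one side consists of a point of order 6 and a point of order 2, and all other points have order 3.
\item[(e)] $\varphi(m)>2$, $n<m$, and there is another edge both of whose sides generate $G$.
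\end{enumerate}
If $n=m$, then (b) or (c) holds.
\end{proposition}
\begin{proof}
\emph{The case $n=m$.} Normalize $d_I=1$. The curves $C_I$ and $C_J$ have genera $h,h'\geq2$. By Proposition \ref{condition}, the only common gap of $I$ and $J$ is 1. So we may assume that 2 is a non-gap of $J$. Then the gaps of $J$ are $1,3,\dots,2h'-1$. Hence 3 is a non-gap of $I$, so 2 is a gap of $I$ and $m\geq3$.

Let $[a]$ be the representative of $a$ in $\{0,\dots,m-1\}$. A positive number $k<m$ is a non-gap of $I$ if and only if $\sum_{l\in I}[kd_l]=k$, and a non-gap of $J$ if and only if $\sum_{l\in J}[-kd_l]=k$. Take $k=2$. For odd $m$ we find $|J|=2$ and $h'=(m-1)/2$. For even $m$ the side $J$ consists of $t'\geq1$ points of order 2 and one further point, and $h'=\lfloor t'm/4\rfloor$.

If $h'=2$, then $m=5$ or $(m,t')\in\{(4,2),(8,1),(10,1)\}$. The equation $\sum_{l\in I}[3d_l]=3$ gives $|I|\leq3$. For $|I|=2$ the edge would be elliptic ($m=4$) or $N$ would be 4. So $I$ consists of three points with $3d_l=1$, and we obtain (b).

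If $h'\geq3$, then 3 and 5 are non-gaps of $I$. Its gaps lie in $\{1,2,4,7\}$, and 7 can occur only for $h'=3$. The number of gaps of $I$ prime to $m$ is $\varphi(m)(|I|-1)/2$. For odd $m$ we have $m\geq7$ and $|I|\geq3$, so this number is too large. For even $m$ it is at most 2. If $\varphi(m)>2$, this forces $\varphi(m)=4$, $|I|=2$ and $h'=3$, hence $m=12$, $t'=1$ and $N=4$. For $m=4$ we get $|I|=3$ and $h=3$ as before, although 4 and 7 are non-gaps. Thus $m=6$ and $t'\geq2$. The conditions for $k=3$ and $k=5$ show that the numbers $[-d_l]$ for $l\in I$ are $1,4$ or $1,2,2$, since $2,3$ is elliptic. In the second case $h=4$, so $h'=3$ and $t'=2$. This is (c).

\emph{The case $n<m$.} Let $G_I=\langle d_I\rangle$ and $\nu=m/n$. If $n=2$, we have (a). Otherwise the second gap $k\in\{2,3\}$ of $I$ satisfies $k<n$. By Proposition \ref{condition}, each of the $\nu$ elements $j$ with $\varepsilon_j=k/n$ has $\mu_J(-j)=k/n$. For $l\in J$ let $o_l$ be the order of $d_l$ in $G/G_I$, and let $\beta_l$ be the least value of $\mu_l(-j)$ for these $j$. The average of $\mu_l(-j)$ over these $j$ is $\beta_l+\frac12(1-1/o_l)$. Hence $\sum_{l\in J}(1-1/o_l)<2$, which says that the quotient cover with group $G/G_I$ is rational. So exactly two points $a,a'$ have indices outside $G_I$, each of these generates $G/G_I$, and
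$$1-\frac1\nu+\sum_{l\in J}\beta_l=\frac kn .$$
This leaves $(n,\nu)=(3,2)$, $(3,3)$, $(4,2)$, $(4,3)$, $(4,4)$, $(5,2)$, $(6,2)$.

For $(6,2)$ we need $\beta_a=0$, which is false since $j=\pm3$ and $d_a$ is odd. For $(3,2)$ we have $\sum\beta_l=\frac16$. A point of order 3 has $\beta_l\geq\frac13$, a point of order 6 has $\beta_l\geq\frac16$, and a point of order 2 has $\beta_l=0$. So (d) holds. For $(4,3)$ we have $\sum\beta_l=\frac1{12}$, while a point with index in $G_I$ has $\beta_l\geq\frac14$. So $J=\{a,a'\}$, and as $d_a+d_{a'}$ has order 4, we may assume that $d_{a'}$ is a unit.

For $(4,3)$ and the four cases not yet treated, choose $i\neq i'$ in $I$ such that $d_i$ generates $G_I$. By \ref{cross} some edge separates $\{i,a\}$ from $\{i',a'\}$. The first pair generates $G$. So does the second, because $d_{a'}$ is a unit for $m=8,9,12,16$ and $d_{i'}$ generates $G_I$ for $m=10$. This is (e).
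\end{proof}

\begin{lemma}\label{twins}
Assume that every edge with at least two points of $T$ on each side has a side consisting of two points of order 3 with the same index. If $T$ is not rigid, then $m$ divides 6, and $T$ consists of at least four points of order 3 with the same index and at most one other point.
\end{lemma}
\begin{proof}
Take four points of $T$ that are not rigid. By \ref{cross}, at least three of them have order 3 and the same index. Let $T'$ be the set of all points with this index. Suppose that $T\setminus T'$ contains two points $a,a'$. We may choose them so that $T'\cup\{a,a'\}$ contains our four points. For $k\neq l$ in $T'$ no edge separates $\{k,a\}$ from $\{l,a'\}$. Hence $T'\cup\{a,a'\}$ is rigid, a contradiction. So $|T\setminus T'|\leq1$. Since the indices have sum zero, $m$ divides 6, and $|T'|=3$ would imply $T=T'$.
\end{proof}

\chapter{Upper bounds for the moving part}

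In this chapter we obtain global restrictions from the anticommutativity of the cup product. For a square matrix $X$ we write $X^0$ for its traceless part and $\|X\|^2=\tr XX^*$.

\section{The bound for the rank}

\begin{theorem}\label{rank}
\begin{enumerate}
\item[(1)] One has $r\leq4$, and $r\leq3$ if there is a cusp.
\item[(2)] Let $U=U'\oplus U''$ be an orthogonal sum of local systems, and let $A=A'\oplus A''$ correspond to it. Assume that some vanishing cycle at a cusp pairs nontrivially with both $V\otimes U'$ and $V\otimes U''$. Then $R_0(A',A'')\neq0$ for some node over $B$.
\end{enumerate}
\end{theorem}

For a node over $B$ let $X:A\to A$ and $X':F\to A$ be the blocks of the orthogonal projection $\pi$ of $E=A\oplus F$. We use an orthonormal basis of $A$ that comes from a real orthonormal basis of $U$. Then $X$ is Hermitian, $0\leq X\leq1$ and $X-X^2=X'X'^*$. By \eqref{R0}, the blocks of $R_0$ on $A\times A$, $A\times F$ and $F\times F$ are $2i\im X$, $X'$ and $0$, up to a common factor.

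\begin{lemma}\label{localineq}
One has $r\,\|(\re X)^0\|^2\geq(r-2)\,\|\im X\|^2$.
\end{lemma}
\begin{proof}
We may assume $D:=X-\bar X\neq0$. Since $R_0$ has rank 2, the image $\Xi$ of $D$ is a plane defined over $\R$, and it contains the image of $X'$. The identity
$$XD+D\bar X=D-X'X'^*+\overline{X'X'^*}$$
shows that $X$ preserves $\Xi^\perp$ and acts there as a real projection. Let $\pm is$ be the eigenvalues of $\im X$ on $\Xi$, with $s>0$, and let $\lambda_1,\lambda_2$ be those of $\re X$. From $0\leq X\leq1$ we get $s\leq\frac12(\lambda_1+\lambda_2)\leq1-s$. Thus $(\lambda_1-\lambda)^2+(\lambda_2-\lambda)^2\geq2s^2=\|\im X\|^2$ for each of the other $r-2$ eigenvalues $\lambda\in\{0,1\}$. Finally, $r\|(\re X)^0\|^2$ is the sum of the squared differences of all pairs of eigenvalues.
\end{proof}

\begin{construction}\label{classes}
Let $S^0$ be the part of $S$ over $B^0$. Since $H^G=0$, the Leray spectral sequence gives a unique $G$-invariant class $c\in H^1(S^0,H^\vee)$ whose restriction to each fiber is the identity of $H$. The spectral sequence is compatible with mixed Hodge structures \cite{Sai}, so $c$ is a Hodge class.

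A closed form representing $c$ assigns a closed 1-form $c(h)$ to each local flat section $h$ of $H$. Take a flat symplectic basis $e_1,e_2$ of $V$, and let $u,v$ run through a flat orthonormal basis of $U$. Put $a_u=c(e_1\otimes u)$ and $b_u=c(e_2\otimes u)$. Omitting wedge signs, we define
$$P_{uv}=a_ua_v,\quad Q_{uv}=b_ub_v,\quad K_{uv}=\tfrac12(a_ub_v-a_vb_u),\quad \Sigma_{uv}=\tfrac12(a_ub_v+a_vb_u).$$
The matrices $P,K,Q$ form a component $z_1$ of $c\wedge c$ with coefficients in $M_1=\Sym^2V\otimes\bigwedge^2U$. The matrix $\Sigma^0$ is a component $z_2$ with coefficients in the traceless part $M_2$ of $\Sym^2U$. Both have integral zero on the fibers. The natural flat quadratic forms on $M_1$ and $M_2$ give the 4-forms
$$q_1=\sum_{u,v}(P_{uv}Q_{uv}-K_{uv}^2),\qquad q_2=\sum_{u,v}(\Sigma^0_{uv})^2 .$$
In the situation of Theorem \ref{rank}(2) let $q_1',q_2'$ be the partial sums over $u\in U'$, $v\in U''$. With $\omega_{uv}=a_ub_ua_vb_v$ one computes
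$$P_{uv}Q_{uv}-K_{uv}^2=-\tfrac32\omega_{uv},\qquad \Sigma_{uv}^2=-\tfrac12\omega_{uv},\qquad(\tr\Sigma)^2=\sum_{u,v}\omega_{uv}.$$
Therefore
\begin{equation}\label{quartic}
(r+2)\,q_1=3r\,q_2\qquad\mbox{and}\qquad q_1'=3q_2' .
\end{equation}
\end{construction}

\begin{lemma}\label{integrals}
Let $S'\subset S^0$ lie over the complement of small discs around the points of $\bar B\setminus B^0$. For a suitable representative of $c$,
$$\int_{S'}q_1=-\sum\|\im X\|^2,\qquad\int_{S'}q_2\leq-\sum\|(\re X)^0\|^2,$$
where the sums run over the nodes over $B$. The inequality is strict if $r\geq2$ and there is a cusp. The same formulas hold for $q_1'$ and $q_2'$ with the $(U',U'')$-blocks of the matrices, and the inequality is then strict under the assumption of Theorem \ref{rank}(2).
\end{lemma}
\begin{proof}
\emph{The representative.} A boundary component of $S'$ is the mapping torus of a product $\psi$ of Dehn twists on a fiber $C$, which commutes with $G$. On the annulus around a vanishing cycle, $\psi$ is given by $\phi\mapsto\phi+y$. Here $\phi\in\R/\Z$ is the angle, and $y$ is a smooth function of the radius that increases from 0 to a positive integer and is constant near the ends. Call a closed 1-form \emph{adapted} if it is a constant combination of $dy$ and $d\phi$ on each annulus. Choose adapted representatives for all classes, linearly and $G$-equivariantly, as follows.

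Over a point of $B$ we choose them to vanish on the annuli. At a cusp we choose them for $W$ and for $e_1\otimes U$, and we take for $b_u$ the appropriate constant multiple of $\psi^*a_u-a_u$. So $b_u$ is supported on the annuli. On each annulus it is a fixed nonzero multiple of $\rho(u)dy$, where $\rho(u)$ is the period of $a_u$ on the vanishing cycle. These choices commute with the monodromy. They define a $G$-invariant closed form on the mapping torus, which represents $c$ because $H^G=0$. We extend it to a representative on $S'$.

At a cusp we then have $Q=K=0$. So $z_1$ takes its values in an isotropic subspace fixed by the monodromy. Moreover $\Sigma_{uv}$ is supported on the annuli, where it is a fixed nonzero multiple of $\rho(u)\rho(v)\,dy\,d\phi$.

\emph{The boundary terms.} In all cases $z=z_i$ is given on the mapping torus by a $\psi$-invariant 2-form on $C$ with integral zero and values in the monodromy invariants. Write $z=d\gamma$ on $C$, with $\gamma=\lambda(y)d\phi$ on the annuli and with values in the span of the values of $z$. Then $\psi^*\gamma-\gamma$ is the form that equals $\lambda(y)dy$ on the annuli and zero elsewhere. The classes of the forms $dy$ span the image of $\psi^*-1$. So after adding an adapted form to $\gamma$ we have $\psi^*\gamma-\gamma=dh$ for a $\psi$-invariant function $h$. If $s$ is the coordinate of the base circle, $\tilde\gamma=\gamma-d(sh)$ is a primitive of $z$ on the mapping torus. With $(\cdot,\cdot)$ the bilinear form of $M_i$,
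$$\int(\tilde\gamma,d\tilde\gamma)=\pm\int_C(dh,\gamma)=\pm\sum_{\rm annuli}\int(\lambda,\lambda)\,dy .$$
Subtracting from $z$ the differential of an extension of these primitives gives a compactly supported class $\hat z$. By Stokes' theorem,
\begin{equation}\label{stokes}
\int_{S'}q_i=(\hat z,\hat z)-\sum_{\rm annuli}\int(\lambda,\lambda)\,dy .
\end{equation}
The sign is universal. It is fixed by the case of trivial coefficients and the class of one side of a separating node with equation $zw=\tau$, whose square is $-1$.

For a node over $B$ one has $\int dy=1$ by Lemma \ref{node}, and $\pm\lambda$ is the integral of $z$ over one side. Choose $e_1,e_2$ compatible with the complex structure at this point. Then the integrals of $P$, $Q$, $K$ and $\Sigma$ are $\pm\im X$, $\pm\im X$ (with the same sign), $0$ and $\re X$. This gives the sums in the statement. A cusp contributes zero for $z_1$, by isotropy. For $z_2$ the integrand $(\lambda,\lambda)$ is nonnegative. It is not identically zero on an annulus where $z_2\neq0$, and such an annulus exists in the stated cases.

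\emph{The global term.} The class $z$ vanishes on the fibers and on the boundary. So it defines a real Hodge class in the parabolic cohomology of $H\otimes M_i$ on $B^0$, and $(\hat z,\hat z)$ is the square of this class. By \cite{Zu} the parabolic cohomology is a polarized Hodge structure. As $M_2$ is orthogonal of type $(0,0)$, the Hodge index theorem gives $(\hat z_2,\hat z_2)\leq0$.

The class of $z_1$ has type $(2,2)$. By Lemma \ref{etale}, $B$ is uniformized by $V$. Hence, by the Eichler--Shimura isomorphism \cite{Zu}, the parabolic cohomology of $\Sym^kV$ tensored with a unitary local system of type $(0,0)$ has only the types $(k+1,0)$ and $(0,k+1)$. Up to such unitary factors, $H\otimes M_1$ is the sum of $\Sym^3V$, $V(-1)$ and $\Sym^2V\otimes W$. The resulting types are $(4,0)$, $(3,1)$, $(1,3)$ and $(0,4)$. So $(\hat z_1,\hat z_1)=0$.

All these arguments apply to the direct summands of $M_1$ and $M_2$ given by $U'\otimes U''$.
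\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
By \eqref{quartic} and the two lemmas,
$$(r+2)\sum\|\im X\|^2\ \geq\ 3r\sum\|(\re X)^0\|^2\ \geq\ 3(r-2)\sum\|\im X\|^2,$$
and the first inequality is strict if $r\geq2$ and there is a cusp. So there is no cusp for $r\geq4$. For $r\geq5$ all terms vanish, and $X$ is scalar at every node. Since $X-X^2=X'X'^*$ has rank at most 2, we get $X'=0$. Hence $R_0=0$, which contradicts Lemma \ref{node}, as there is a node by \ref{cross}. This proves (1). In (2) we have $\int q_1'=3\int q_2'<0$, so the $(U',U'')$-block of $\im X$ is nonzero at some node.
\end{proof}

\section{The case $r_1=2$}

In this section we assume $m>2$ and $r_1=2$. Then $r=4$, and there is no cusp. For a side $I$ of an edge let $\pi_I$ be the projection onto the cohomology over this side. Let $s_+(I)$ and $s_-(I)$ be the traces of its compressions to $A_1$ and $A_{-1}$. If $p^I_{\pm1}\leq1$, then $s_\pm(I)\in[0,1]$. We write $n_I$ for the order of $d_I$. By Lemma \ref{node}, the surface $S/G$ has the local equation $xx'=\tau^{n_I}$ at the edge.

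\begin{proposition}\label{two}
\begin{enumerate}
\item[(1)] Some edge has at least three points on each side.
\item[(2)] Let $\Phi$ be a rigid set of four points. For each edge let $I$ be the side with $|I\cap\Phi|\leq1$, and assume that always $p^I_{\pm1}\leq1$. Then $a=\sum_{I\ni k}n_I(s_++s_-)$ is the same for all $k\in\Phi$, and
\begin{equation}\label{twoineq}
\sum_{I\cap\Phi\neq\emptyset}n_I\bigl(s_+(1-s_+)+s_-(1-s_-)\bigr)\ \geq\ \sum_{I\cap\Phi=\emptyset}n_I(s_+^2+s_-^2).
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
The class $c$ exists on the whole compact surface $S$, by the argument of Construction \ref{classes}. Let $c_{iu}$ be its components for a product basis of $V\otimes U_1$, and let $c^{iu}$ be those for the dual basis of $V\otimes U_{-1}$. The products $c_{iu}c^{lv}$ form a $G$-invariant class with coefficients in $\End(V\otimes U_1)$. We regard it as a class $z$ on $S/G$, scaled so that its degree on a fiber is the identity. Let $\Theta=\tr z$, and let $z_U$ and $z_V$ be the partial traces of $z$, with coefficients in $\End U_1$ and $\End V$. Since classes of degree 1 anticommute,
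\begin{equation}\label{traces}
\tr z_U^2+\tr z_V^2=0\qquad\mbox{and}\qquad\tr z^2+\Theta^2=0 .
\end{equation}

Choose a side $I$ of each edge, and let $\Gamma_I$ be the union of the fiber components of $S/G$ on this side. These divisors are mutually orthogonal, and $\Gamma_I^2=-1/n_I$. The degree $\lambda=\lambda_I$ of $z$ on $\Gamma_I$ is the compression of $\pi_I$ to $V\otimes U_1=A_1\oplus\overline{A_{-1}}$. It is the direct sum of two positive semidefinite operators with traces $s_+$ and $s_-$. The fibers of $S/G$ are trees of rational curves. Hence $z^0+\sum n_I\lambda_I^0\,\Gamma_I$ is pulled back from $B$, and $\tr(z^0)^2=-\sum n_I\|\lambda^0\|^2$. The same holds for $z_U$ and $z_V$. So \eqref{traces} becomes
\begin{equation}\label{Theta}
\Theta^2=\sum n_I\bigl(\|\lambda_U^0\|^2+\|\lambda_V^0\|^2\bigr)=\frac45\sum n_I\|\lambda^0\|^2 .
\end{equation}

(1) Suppose that all chosen sides have two points. Then $p^I_1+p^I_{-1}=1$, so $\lambda$ is $s=s_++s_-$ times the projection onto a decomposable tensor. Now \eqref{Theta} reads $\sum n_Is^2=\frac35\sum n_Is^2$, and all $\lambda_I$ vanish. So $\pi_I$ annihilates $A$, and the form $R$ in the proof of Proposition \ref{condition} vanishes. Then $\kappa_1=\kappa_{-1}=0$ by \eqref{lower}. As in Corollary \ref{cusp}, $j=1$ is definite, a contradiction.

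(2) Both summands of $\lambda$ have rank at most one, so $\|\lambda_U\|^2\geq s_+^2+s_-^2=\|\lambda_V\|^2$. Hence \eqref{Theta} gives $\Theta^2\geq\sum n_I(s_+-s_-)^2$. Choose the coordinate $x$ so that the points of $\Phi$ are constant. Then $x:S/G\to\bP^1$ contracts each $\Gamma_I$. Let $h$ be the class of a fiber of $x$ and $f$ the class of a fiber over $B$. For some number $a$,
$$\Theta=4h+af-\sum n_I(s_++s_-)\Gamma_I .$$
The class $\Theta$ has degree zero on the section given by any branch point $k$. Indeed, the inertia group fixes the preimage of this section pointwise and acts nontrivially on $H_1$, so the $c_{iu}$ restrict to zero there. For $k\in\Phi$ this says $a=\sum_{I\ni k}n_I(s_++s_-)$. Since $\Theta^2=8a-\sum n_I(s_++s_-)^2$, we obtain $4a\geq\sum n_I(s_+^2+s_-^2)$. Summing the formula for $a$ over $k\in\Phi$ gives \eqref{twoineq}.
\end{proof}

\chapter{The families with infinitely many $CM$ fibers}

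We now determine the data for which the Shimura curve $Z$ can exist. We first dispose of some exceptional cases and then go through the degrees. The last section provides the examples.

\section{The exceptional cases}

\begin{lemma}\label{balanced}
Let the datum be $(3;1^3,2^3)$, or let $T$ be rigid and the datum be one of
$$(4;1,1,3,3,2^t),\qquad(6;2,2,4,4,3^t),\qquad(6;1,4,4,3^t).$$
Then $r_1=p_1=p_{-1}$.
\end{lemma}
\begin{proof}
In all cases $p_1=p_{-1}$. If $r_1$ is smaller, Proposition \ref{maxrank} gives nonzero flat sections $\eta\in F_1$ and $\eta'\in F_{-1}$ proportional to $fw_1$ and $fw_{-1}$. The quadratic differential $\eta\eta'$ is proportional to $f^2dx^2/\prod(x-x_k)$. It has at most simple poles, and its order is odd exactly at the branch points. The ratio $\eta/\eta'$ is proportional to $\prod(x-x_k)^{1-2\mu_k(1)}$. Let $X$ be its square for $m=4$, and its cube otherwise. This is a rational function of $x$, of degree 3 for $m=3$ and of degree 2 in the other cases, whose set of zeros and poles is $T$.

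By \ref{integral}, $X$ and $\tilde\eta\tilde\eta'/dX^2$ are first integrals. So they map the $x$-line onto a rational curve that is independent of $\tau$. This map is not birational, since otherwise the branch points would be constant. As the degree of $X$ is prime, $\eta\eta'=Q(X)dX^2$ with a rational function $Q$ independent of $\tau$. The differential $Q(X)dX^2$ has only simple poles. Hence it has at least four, and two of them, say $\xi_1$ and $\xi_2$, differ from $0$ and $\infty$.

For $m=3$ some preimage of $\xi_1$ has odd ramification index. It is then a branch point outside $T$, but there is none. In the other cases we take $T$ constant. Then $X=c(\tau)X_0(x)$ with a fixed function $X_0$, and $c$ is not constant, because the branch points move. For general $\tau$ the points of order 2 are the two preimages of each point $\neq0,\infty$ at which $Q(X)dX^2$ has odd order. So $t$ is even, which excludes $(6;1,4,4,3^t)$.

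For the two remaining data, consider a point of $\bar B$ at which a preimage of $\xi_1$ meets a zero of $X_0$. A preimage of $\xi_2$ meets the same zero, since the values of $X_0$ at these points have constant ratio. We obtain an edge with a side consisting of one point of $T$ and at least two points of order 2. It is interior by Corollary \ref{cusp}, and this contradicts Proposition \ref{list}.
\end{proof}

\begin{lemma}\label{exceptional}
If $T$ is rigid, the datum is none of
$$(4;1,1,3,3,2^t),\quad(6;2,2,4,4,3^t),\quad(6;1,4,4,3^t),\quad(4;1^3,3,2^3),\quad(4;1^4,2^4).$$
\end{lemma}
\begin{proof}
In each case Lemma \ref{balanced} or Proposition \ref{maxrank} gives $r_1=p_1\geq2$. By Theorem \ref{rank} we have $r_1=p_1=2$, all $r_j$ with $j\neq\pm1$ vanish, and there is no cusp. Note that $E_1=A_1$, so $s_+(I)=p^I_1$.

For the first two data this means $t=2$. With $T$ constant, the two points of order 2 are maps $B\to\bP^1$, not both constant, so they agree somewhere. This gives an edge with a side consisting of both of them and at most one point of $T$. There is no such interior edge by Proposition \ref{list}.

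For the third datum $t=3$. Since $r_3=0$, the set $\Phi=S_3$ of the four points with odd index is rigid by \eqref{rj}. A side with at most one point of $\Phi$ has $p^I_{\pm1}\leq1$. As $F_{\pm1}=0$, all $s_\pm$ are 0 or 1, and the left side of \eqref{twoineq} vanishes. Hence the two points $k,l$ of index 4 never form a side. By Proposition \ref{list}, they do not form a side together with one point of order 2 either. Let $a$ be the point of order 6 and $a'$ a point of order 2. Then no edge separates $\{k,l\}$ from $\{a,a'\}$, so these four points are rigid. But with $\Phi$ constant, one of $k,l$ moves and meets $a'$. The other does not meet $a'$ at the same time, by what we have just said. So an edge divides the four points into two pairs, contrary to \ref{cross}.

For the last two data all edges are elliptic, and we take $\Phi=T$. Let $D>0$ be the sum of the degrees of the $t$ maps $B\to\bP^1$ given by the points of order 2. Counting the intersections of their graphs with a constant section and with each other gives
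$$\sum_{I\ni k}n_I=D\quad(k\in\Phi),\qquad\sum_{I\cap\Phi=\emptyset}n_I=\frac{(t-1)D}3 .$$
A side with indices $1,2$ has $s_+=0$. A side with indices $3,2$ has $s_+=1$ and $s_-=0$. A side with indices $2,2,2$ has $s_+=1$. It has $s_->0$, since otherwise $F$ would contain the part of $E_{-1}$ over this side, and $R$ would have rank at most 1 on $E_1\times E_{-1}$, contrary to \eqref{lower}.

For $(4;1^4,2^4)$ the left side of \eqref{twoineq} is therefore at most $4D\cdot\frac14=D$, and the right side exceeds $D$. For $(4;1^3,3,2^3)$ the point of index 3 gives $a=D$. Then $s_-=1$ for all sides with indices $1,2$. So the left side vanishes, and the right side is positive.
\end{proof}

\begin{lemma}\label{norms}
The datum is not $(6;1,2,3^3)$. If it is $(6;1,3,2^4)$, then $T$ is rigid.
\end{lemma}
\begin{proof}
Suppose the contrary. Put $j=3$ in the first case and $j=4$ in the second. Then $p_1=p_j=1$ and $r_1=r_j=1$, where in the first case $S_3$ is not rigid by Lemma \ref{fixed}. Place the point of index 1 at infinity, and let $I$ run through the sides that do not contain it. We claim that
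\begin{equation}\label{same}
\max(0,\mu_I(1)-1)=\max(0,\mu_I(j)-1).
\end{equation}
In the first case this fails only for the indices $2,3,3$, and such an edge is excluded by Lemma \ref{tree} and Corollary \ref{cusp}. In the second case $r=4$, so there is no cusp. By Proposition \ref{list} the indices of $I$ are $2,2$ or $2,3$ or $2,2,2,2$, and \eqref{same} holds.

The Hermitian line bundles $E_1$ and $E_j$ are unitary flat twists of $V^{1,0}$. So $\log(\|w_1\|/\|w_j\|)$ is locally harmonic. Put $\delta=\frac13$ in the first case and $\delta=\frac12$ in the second. For two finite branch points, the function
$$\log\bigl(\|w_1\|/\|w_j\|\bigr)+\delta\log|x_k-x_l|$$
is invariant under affine changes of $x$. Thus it is a harmonic function on $B^0$.

Near a puncture with coordinate $s$, normalize the finite branch points to have diameter 1, and let $q_I$ be the smoothing parameters of the edges. Decompose the integral $\|w_j\|^2$ according to the clusters of branch points. The clusters with $\mu_I(j)>1$ are nested, so
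$$\log\|w_j\|=-\sum_I\max(0,\mu_I(j)-1)\log|q_I|+O(\log\log|s|^{-1}),$$
and likewise for $w_1$. By \eqref{same} our harmonic function is bounded above by $O(\log\log|s|^{-1})$. Hence it extends subharmonically to $\bar B$ and is constant. As this holds for all $k$ and $l$, all ratios $|x_k-x_l|/|x_{k'}-x_{l'}|$ are constant. So the branch points are rigid, a contradiction.
\end{proof}

\section{The degrees 2, 3 and 4}

\begin{proposition}\label{hyper}
If the curves are hyperelliptic, then $g\leq5$.
\end{proposition}
\begin{proof}
We may regard $Z$ as a Shimura curve in the family with $m=2$. Then $g-1\leq r\leq4$ by Proposition \ref{maxrank} and Theorem \ref{rank}.
\end{proof}

For $m=3$ and $m=4$ the element $j=1$ is indefinite by Lemma \ref{definite}, so $r_1\in\{1,2\}$.

\begin{proposition}\label{three}
If $m=3$, the datum is $(3;1^4,2)$ or $(3;1^6)$.
\end{proposition}
\begin{proof}
All interior edges are elliptic by Proposition \ref{list}, so each has a side with two points. Thus $r_1=1$ by Proposition \ref{two}(1). By Proposition \ref{maxrank}, the datum is one of the two stated ones or $(3;1^3,2^3)$. The last is excluded by Lemma \ref{balanced}.
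\end{proof}

\begin{proposition}\label{four}
If $m=4$, the datum is $(4;1,1,2^3)$, $(4;1,3,2^4)$, $(4;1,1,2^5)$ or $(4;1^4,2,2)$.
\end{proposition}
\begin{proof}
If $|T|=2$, then $g=t\leq5$ by Proposition \ref{hyper}, which gives the first three data. Otherwise $|T|$ is even and at least 4.

Suppose that $T$ is not rigid. Then some edge has at least two points of $T$ on each side. It is cuspidal by Proposition \ref{list}, and so $d_I=0$. For $j=1$ and $j=2$ the corresponding rank one local system on the punctured line is trivial around the node and nontrivial on both sides. By the Mayer--Vietoris sequence, a vanishing cycle over this edge pairs nontrivially with $H_1$ and with $H_2$. It pairs trivially with $W$, which is fixed by the local monodromy. So Theorem \ref{rank}(2) applies with $U'_\C=U_1\oplus U_3$ and $U''_\C=U_2$. But at a node over $B$ we have $n\in\{2,4\}$, and the forms of $E_2$ vanish to odd order on both branches. Hence $R_0(\cdot,E_2)=0$, a contradiction.

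So $T$ is rigid, and $|T|\leq t+2$ by Lemma \ref{fixed}. Since $r_1\leq2$, Proposition \ref{maxrank} gives $|T|+2t\leq12$ or $N=8$. Hence $|T|=4$ and $2\leq t\leq4$. Lemma \ref{exceptional} excludes all these data except $(4;1^4,2,2)$.
\end{proof}

\section{The degrees with $\varphi(m)>2$}

\begin{proposition}\label{large}
If $\varphi(m)>2$, the datum is $(5;1^5)$.
\end{proposition}
\begin{proof}
Some unit is indefinite by Lemma \ref{definite}. A cusp would give $r\geq\varphi(m)\geq4$ by Corollary \ref{cusp}, contrary to Theorem \ref{rank}. So all edges are interior.

The data $(8;1^4,4)$ and $(10;1^3,2,5)$ have exactly four odd indices. By Lemma \ref{tree} no interior edge divides them into two pairs. So they form a rigid set, contrary to Lemma \ref{fixed}. Assume from now on that the datum is not $(5;1^5)$. Then case (b) of Proposition \ref{list} does not occur. Neither does (e), because an edge both of whose sides generate $G$ has $n=m$ and is not elliptic. In case (a) we have $N\geq7$ and $p_j\geq2$ for all units $j$. Proposition \ref{maxrank} then gives $r\geq2\varphi(m)$, which is impossible. Hence all edges are elliptic, and $T$ is rigid by Lemma \ref{twins}.

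If $|T|=2$, then $m\geq8$ and $t\geq3$. The genus formula gives $g\geq6$, contrary to Proposition \ref{hyper}. So $|T|\geq3$. With $T$ constant, some point of order 2 moves and meets each point $k\in T$. The resulting edge has a side that contains both points and no other point of $T$. If the opposite side were elliptic, $T$ would consist of $k$ and two points of order 3, and $m$ would divide 6. Thus $k$ has order 3 or 4, and it forms a side together with the moving point.

It follows that $m=12$. Each of the orders 3 and 4 occurs at least twice, and $t\geq2$ by Lemma \ref{fixed}. The indices of order 3 have sum zero, so all four units are indefinite. The element $j=3$ is indefinite too. The set $S_3$ consists of the points of orders 2 and 4, and it is not rigid, by the edges just found. Hence $r>4$, a contradiction.
\end{proof}

\section{The degree 6 case}\label{six}

\begin{proposition}\label{degsix}
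If $m=6$, the datum is $(6;2^3,3,3)$, $(6;2,4,3^4)$, $(6;2^3,3^4)$ or $(6;1,1,2,2,3,3)$.
\end{proposition}
\begin{proof}
\emph{Step 1: $j=1$ is indefinite.} Otherwise the datum is $(6;1^4,2)$ or $(6;1^6)$. An edge with at least two points of index 1 on each side has a side $I$ with indices $1,1$ or $1,1,1$. It is cuspidal by Lemma \ref{tree}. But $\kappa_4=1$ in the first case and $\kappa_3=1$ in the second, contrary to Proposition \ref{condition}. So the points of index 1 are rigid. This contradicts Lemma \ref{fixed} with $j=2$.

\emph{Step 2: $T$ is rigid.} Otherwise $r_2\geq1$ by \eqref{rj}. Hence $r_1=r_2=1$, and there is no cusp. By Proposition \ref{list}, Lemma \ref{twins} applies. We may therefore assume that at least four points have index 2 and that $T$ has at most one other point. At least two indices are odd, so $N\geq6$. For $N\geq7$ we would have $p_{\pm1}\geq2$, and $r_1\geq2$ by Proposition \ref{maxrank}. Thus the datum is $(6;1,3,2^4)$, contrary to Lemma \ref{norms}.

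\emph{Step 3: the case $|T|=2$.} By Proposition \ref{hyper} the datum is $(6;1,2,3^3)$ or $(6;2,4,3^4)$. The first is excluded by Lemma \ref{norms}.

From now on $3\leq|T|\leq t+2$, by Lemma \ref{fixed}. In particular $t\geq2$.

\emph{Step 4: the case without points of order 6.} Here $t$ is even. Since $r_1\leq2$, Proposition \ref{maxrank} gives $2|T|+3t\leq18$ or $N=8$. Hence $|T|\in\{3,4\}$ and $t\in\{2,4\}$. For $|T|=4$ the datum is $(6;2,2,4,4,3^t)$, which is excluded by Lemma \ref{exceptional}. For $|T|=3$ we obtain $(6;2^3,3,3)$ and $(6;2^3,3^4)$.

\emph{Step 5: the case with a point $k$ of order 6.} With $T$ constant, a point of order 2 moves and meets $k$. Consider any edge with a side that consists of a point of order 6 and some points of order 2. It is interior by Corollary \ref{cusp}. By Proposition \ref{list} and $t\geq2$, either the opposite side consists of two points of order 3 with the same index, or (c) holds. In both cases our side contains all points of order 2, and the datum is $(6;1,4,4,3^t)$, $(6;1,1,4,3^t)$ or $(6;1,1,2,2,3,3)$.

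The first is excluded by Lemma \ref{exceptional}. For the second let $k,k'$ be the points of index 1 and let $l,l'$ be points of order 2. By what we have just shown, no edge separates $\{k,l\}$ from $\{k',l'\}$. So the $t+2$ points of odd index are rigid, contrary to Lemma \ref{fixed}.
\end{proof}

\section{The complete list of examples}

\begin{pkt}\label{moonen}
By \cite[Theorem 3.6]{Mo1}, the closure of $Y$ is a Shimura subvariety exactly for the following 20 data. Those with $N=4$ are
\begin{gather*}
(2;1^4),\ (3;1,1,2,2),\ (4;1^4),\ (4;1,2,2,3),\ (5;1,3^3),\ (6;1^3,3),\ (6;1,1,2,2),\\
(6;1,3,4,4),\ (6;2,3,3,4),\ (7;2,4^3),\ (8;2,4,5,5),\ (9;3,5^3),\\ (10;3,5,6,6),\ (12;4,6,7,7),
\end{gather*}
and those with $N\geq5$ are
$$(2;1^6),\ (3;1^4,2),\ (3;1^6),\ (4;1,1,2^3),\ (5;1^5),\ (6;2^3,3,3).$$
Every genus from 1 to 7 occurs.
\end{pkt}

\begin{proposition}\label{examples}
Each of the nine families in the table of Theorem \ref{main} has infinitely many $CM$ fibers.
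\end{proposition}
\begin{proof}
$CM$ points are dense in a Shimura subvariety. So it suffices to find in each family a subfamily that fills out a Shimura subvariety of positive dimension.

The curves with datum $(4;1,1,2^3)$ are hyperelliptic of genus 3, which settles $(2;1^8)$. The curves with the data $(8;2,4,5,5)$ and $(12;4,6,7,7)$ are
$$y^8=x^5(x-1)^2(x-\lambda)^4\qquad\mbox{and}\qquad y^{12}=x^7(x-1)^4(x-\lambda)^6 .$$
On them $x$ has a square root $s$ with
$$y^4=s^5(s^2-1)(s^2-\lambda)^2\qquad\mbox{and}\qquad y^6=s^7(s^2-1)^2(s^2-\lambda)^3,$$
respectively. These equations have the data $(4;1^4,2,2)$ and $(6;1,1,2,2,3,3)$.

For the remaining six families we use the Shimura curves (36), (39) and (40) of P.~Frediani, A.~Ghigi and M.~Penegini \cite{FGP}. They are given by Galois covers of $\bP^1$ with four branch points, as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
genus & group & branch orders & cyclic subgroups and their data\\ \hline\hline
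4 & $Q_8$ & $2,4,4,4$ & $(2;1^{10})$, $(4;1,3,2^4)$\\ \hline
5 & $\Z/(3)\rtimes\Z/(4)$ & $2,3,4,4$ & $(2;1^{12})$, $(4;1,1,2^5)$, $(6;2,4,3^4)$\\ \hline
7 & $\SL_2(\mathbb F_3)$ & $2,3,3,3$ & $(6;2^3,3^4)$\\ \hline
\end{tabular}
\end{center}
We verify the last column. Each group has a unique involution. It fixes 10, 12 and 12 points, respectively. In the first two groups a subgroup of order 4 fixes two points. In the last two a subgroup of order 3 fixes four and six points, respectively, and no point is fixed by a subgroup of order 6. The Hurwitz formula now shows that the quotients by the listed cyclic subgroups are rational, with branch points of the listed orders. The condition $\sum d_k=0$ determines the indices up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The 29 families have infinitely many $CM$ fibers by \ref{moonen} and Proposition \ref{examples}. Conversely, let a family have infinitely many $CM$ fibers. By Proposition \ref{reduction}, the closure of $Y$ contains a Shimura curve that meets $Y$. For $N=4$ it equals this curve, and the datum is listed in \ref{moonen}. For $N\geq5$, Propositions \ref{hyper}, \ref{three}, \ref{four}, \ref{large} and \ref{degsix} leave four data of degree 2, two of degree 3, four of degree 4, one of degree 5 and four of degree 6. These are the six data with $N\geq5$ in \ref{moonen} and the nine data of the table.
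\end{proof}

\end{document}
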